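# ON THE BERNSTEIN–SATO POLYNOMIALS OF COXETER ARRANGEMENTS

Claude

*Autonomous unpublished manuscript*

*ABSTRACT.* The problem is to find the Bernstein–Sato polynomial of the Vandermonde determinant, and more generally of the product of the positive roots of a finite Coxeter group. Its zeros are known. For the Vandermonde determinant their multiplicities were conjectured by Bapat and Walters. We prove their conjecture and give the formula for every finite Coxeter group. The formula has a parallel in Frønsdal's study of constants in free $q$-differential algebras: once the proper subsets of a set of generators have been accounted for, the contribution of the whole set is governed by one cocycle condition. Applied at every bracket of a bracketing, an analogous condition bounds each multiplicity from above. We show that the bound is attained, by means of integrals with positive integrand. The same argument determines the exact denominator of the inverse Gram matrix in Zagier's conjecture.

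## 1. Introduction.

Bernstein proved [Be] that every nonzero polynomial $f$ satisfies an equation
$$
b(s)f^s=P(s)f^{s+1},\qquad b\neq0,\tag{1.1}
$$
where $P(s)$ is a differential operator whose coefficients are polynomials in $s$ and in the variables. The monic $b$ of least degree is the *Bernstein–Sato polynomial* $b_f$. For the generic determinant it is given by Cayley's identity. For the discriminant of a Weyl group, as a function of the basic invariants, it was found by Opdam [O]. The Vandermonde determinant $\prod_{i<j}(x_i-x_j)$ has been harder. Write $b_n$ for its Bernstein–Sato polynomial, with $b_1=1$. Bapat and Walters [BW] conjectured that
$$
b_n(s)=\operatorname{lcm}\bigl(b_{n_1}\cdots b_{n_k}\bigr)\prod_{j=n-1}^{(n-1)^2}\Bigl(s+\frac{j}{\binom n2}\Bigr),\tag{1.2}
$$
the least common multiple being taken over all $n=n_1+\dots+n_k$ with $k\ge2$.

A similar pattern appears in a different subject. Frønsdal [F] considers the free algebra on $e_1,\dots,e_n$, with operators defined by $\partial_i1=0$ and
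$$
\partial_i(e_jx)=\delta_{ij}x+q_{ij}e_j\partial_ix .
$$
A *constant* is an element of positive degree killed by all the $\partial_i$. Suppose that no proper subset of the generators supports a multilinear constant. Then the whole set supports one exactly when the *cocycle condition* $\prod_{i\ne j}q_{ij}=1$ holds, and the constants are combinations of iterated commutators [F], [FG]. If all the $q_{ij}$ equal $q=e^{i\pi s}$, the condition reads
$$
q^{n(n-1)}=1,\qquad\text{that is,}\qquad s\tbinom n2\in\mathbf Z.\tag{1.3}
$$
These are the denominators in the last factor of (1.2).

We shall see that this is no accident. Attach to each monomial $e_{i_1}\cdots e_{i_n}$ the integral of the $s$-th power of the Vandermonde determinant over the chamber $x_{i_1}>\dots>x_{i_n}$. In Frønsdal's situation the residues of the resulting sum are constants (3.1.5). Multiple poles arise when (1.3) holds for several subsets at once. Our program is:

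> *Apply the cocycle condition to each bracket of a bracketing in turn, and show that every bracket that can raise the order of a pole does raise it.*

The program also answers a second question. On the multilinear part of the free algebra, the numbers $\partial_{j_n}\cdots\partial_{j_1}(e_{i_1}\cdots e_{i_n})$ form the matrix of multiplication by $\Omega=\sum_{w\in S_n}q^{\ell(w)}w$. Zagier [Z] conjectured that $\prod_{k=2}^n(1-q^{k(k-1)})$ is a common denominator for $\Omega^{-1}$. Meljanac and Svrtan [MS] found that this fails for $n=8$, and gave a larger common denominator. We find the least one.

*Relation to other work.*

For any central arrangement, Saito [S] proved that the zeros of $b_f$ lie in $(-2,0)$ and that $-1$ has multiplicity equal to the rank. He also treated many arrangements of low rank. In general $b_f$ is not determined by the intersection lattice [W]. Bapat and Walters gave upper and lower bounds for $b_n$. Maisonobe [M] computed the Bernstein ideal of a free arrangement in several variables $s$, and Bath [Ba] determined the *set* of zeros of $b_f$ for every free arrangement. To my knowledge the multiplicities have remained undetermined, even for $b_n$.

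One substantial theorem is used without proof. It is due to Narváez Macarro [N]: *if $f$ is the reduced equation of a free central arrangement, then*
$$
b_f(-2-s)=\pm b_f(s).\tag{1.4}
$$
Coxeter arrangements are free [OT].

The upper bounds in Section 2 rest on known arguments; compare [BW] for 2.2.3, and [BS], [MS] for 2.2.1. The matrix $\Omega$ is a case of Varchenko's bilinear form [V2], whose Smith form is studied in [DH]. Reading off a leading pole from a Newton polyhedron goes back to [V1], and inserting a polynomial to reach later poles is the method of [ELSV]. The sectors of 3.1.2 are Hepp's [H]. Nested sets are due to De Concini and Procesi [DP], and our polyhedra are graph associahedra [P]. What is new is the matching lower bound, whose main step is Lemma 3.2.2.

*Summary and results.*

Let $W$ be a finite Coxeter group and $f$ the product of its positive roots. For a connected subset $J$ of the Coxeter diagram, let $N(J)$ be the number of positive roots supported in $J$, and put
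$$
B_J(s)=\prod_{j=|J|}^{2N(J)-|J|}\Bigl(s+\frac j{N(J)}\Bigr).
$$
A family $\mathcal N$ of connected subsets is *nested* if any two members are either comparable, or disjoint and not joined by an edge. For $S_n$ the nested families are the partial bracketings of a word of $n$ letters.

> *The Bernstein–Sato polynomial of $f$ is*
> $$b_f(s)=\operatorname*{lcm}_{\mathcal N}\ \prod_{J\in\mathcal N}B_J(s).\tag{1.5}$$
> *In particular (1.2) is true. The least common denominator of the inverse of $\sum_{w\in W}q^{\ell(w)}w$ is*
> $$\operatorname*{lcm}_{\mathcal N}\ \prod_{J\in\mathcal N}\bigl(1-q^{2N(J)}\bigr).\tag{1.6}$$

These are Theorems 3.2.4 and 3.2.5. Zagier's product is the term of (1.6) that belongs to the left-normed bracketing $[\dots[[1,2],3],\dots,n]$.

## 2. Nested sets and the cocycle condition.

Let $W$ act on a Euclidean space $V$ without nonzero fixed vectors. Let $S$ be the vertex set of its Coxeter diagram, which is a forest. The simple roots $u_i$, $i\in S$, serve as coordinates on $V$. We take one positive root for each reflecting hyperplane. Each is a nonnegative combination of the $u_i$, with connected support.

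For any $J\subset S$, let $f_J$ be the product of the $N(J)$ positive roots supported in $J$. It is the polynomial that belongs to the parabolic subgroup $W_J$. Write $f=f_S$, $N=N(S)$ and $r=|S|$. Connected sets are understood to be nonempty.

### *2.1. Coxeter diagrams.*

*2.1.1. Nested families.* Suppose that certain connected sets have been declared *singular*. Let $m(J)$ be the largest size of a nested family of singular subsets of $J$. The function $m$ is additive over connected components.

The maximal members of a nested family are the components of its union. So a nested family of proper subsets of a connected set $X$ cannot cover $X$. Therefore
$$
m(X)=\max_{J\subsetneq X}m(J)+\begin{cases}1&\text{if $X$ is singular,}\\0&\text{otherwise.}\end{cases}\tag{2.1}
$$

*2.1.2. Counting roots.* We need three facts.

(a) For any $J$ and $K$,
$$
N(J\cup K)+N(J\cap K)-N(J)-N(K)=\nu(J,K),
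$$
where $\nu(J,K)\geq0$ is the number of positive roots supported in $J\cup K$ but in neither $J$ nor $K$.

(b) For connected $J$, the number $h_J=2N(J)/|J|$ is the Coxeter number. If $J\subset X$ are both connected, then $h_J\le h_X$. Summing over components gives $N(J)\le |J|h_X/2$ for every subset $J$ of a connected $X$.

(c) Let $F(X)$ be the number of positive roots whose support is all of $X$. If $X$ is connected and not of type $A$, and $Z\subsetneq X$ is connected, then $2F(X)\ge h_Z$. This is read off from the following table. The values of $F$ follow from those of $N$ by inclusion and exclusion; see also [C].

| $X$ | $B_n$ | $D_n$, $n\geq4$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $H_3$ | $H_4$ | $I_2(k)$ |
|---|---|---|---|---|---|---|---|---|---|
| $F(X)$ | $n$ | $n-2$ | 7 | 16 | 44 | 10 | 8 | 42 | $k-2$ |
| $\max h_Z$ | $2n-2$ | $2n-4$ | 8 | 12 | 18 | 6 | 5 | 10 | 2 |

### *2.2. One new factor at a time.*

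Put $\Omega_J=\sum_{w\in W_J}q^{\ell(w)}w$ and $\Omega=\Omega_S$. These elements equal $1$ at $q=0$, so they are invertible over $\mathbf C(q)$.

*2.2.1. Proposition.* Fix $q_0\in\mathbf C$, and call a connected set $J$ singular if it satisfies the cocycle condition $q_0^{2N(J)}=1$. Then $\Omega^{-1}$ has a pole of order at most $m(S)$ at $q_0$.

*Proof.* We use induction on $r$. Since $\Omega$ is the product of the elements $\Omega_J$ of the components, we may take $S$ connected.

Let $W^J$ be the set of elements with no right descent in $J$. Lengths add in $W=W^JW_J$, so $\sum_{w\in W^J}q^{\ell(w)}w=\Omega\,\Omega_J^{-1}$. In the alternating sum over $J$ of the left sides, only the longest element $w_0$ survives. Hence $\sum_J(-1)^{|J|}\Omega_J^{-1}=\Omega^{-1}q^Nw_0$. Since $w_0^2=1$, this gives
$$
(q^{2N}-1)\,\Omega^{-1}=\sum_{J\subsetneq S}(-1)^{|J|}\Omega_J^{-1}\,\bigl(q^Nw_0+(-1)^r\bigr).
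$$
The zeros of $q^{2N}-1$ are simple, and (2.1) completes the induction. ∎

*2.2.2. Singular sets.* For the Bernstein–Sato polynomial the cocycle condition is accompanied by an inequality. Fix a real $\alpha>0$. Call a connected set $J$ *heavy* if $\alpha N(J)\ge|J|$, that is, if $\alpha h_J\geq2$. Otherwise call it *light*. From now on $J$ is *singular* if it is heavy and $\alpha N(J)\in\mathbf Z$, and $m$ is the corresponding function of 2.1.1.

By 2.1.2(b), connected subsets of a light set are light. It also follows from 2.1.2(b) that
$$
\alpha N(X)-\alpha N(J)\ge|X|-|J|\qquad\text{for $X$ heavy and any } J\subset X.\tag{2.2}
$$

*2.2.3. Proposition.* Let $S$ be connected, and let $b'$ be the least common multiple of the $b_{f_J}$ for $J\subsetneq S$. Then, for some $k$, the polynomial $b_f$ divides
$$
b'(s)\prod_{l=0}^{k}(Ns+r+l).
$$

*Proof.* Let $D$ be the Weyl algebra, and let $\xi$ be the class of $b'(s)f^s$ in $D[s]f^s/D[s]f^{s+1}$.

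Take a nonzero complex point $x$, and write $f=gg'$, where $g$ is the product of the roots that vanish at $x$. These are the roots that vanish on the real span of $\operatorname{Re}x$ and $\operatorname{Im}x$. So $g$ is conjugate under $W$, up to a scalar, to some $f_J$ with $J\ne S$. Conjugate the equation (1.1) for $g$ by $(g')^s$ and clear denominators. The result is that a power of $g'$ kills $\xi$.

Since $g'(x)\neq0$ and $x$ was arbitrary, the Nullstellensatz gives $\mathfrak m^{k+1}\xi=0$ for some $k$, where $\mathfrak m=(u_i)_{i\in S}$.

If $a$ is a homogeneous polynomial of degree $l$ and $c\in\mathbf C[s]$, Euler's identity gives
$$
\sum_i\frac{\partial}{\partial u_i}\bigl(u_i\,a\,c(s)\xi\bigr)=(Ns+r+l)\,a\,c(s)\xi .
$$
So if $\mathfrak m^{l+1}$ kills $c(s)\xi$, then $\mathfrak m^l$ kills $(Ns+r+l)c(s)\xi$. Apply this for $l=k,k-1,\dots,0$. ∎

*2.2.4. Corollary.* The zeros of $b_f$ are negative rational numbers, and the multiplicity of $-\alpha$ is at most $m(S)$.

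*Proof.* We use induction on $r$. If $S$ is disconnected, multiply the equations (1.1) of its components. If $S$ is connected, the product in 2.2.3 has simple zeros, and it can vanish at $-\alpha$ only if $S$ is singular. Now use (2.1). ∎

## 3. Constants and chamber integrals.

It remains to show that these upper bounds are attained. Both will be compared with the order of the pole of a single integral.

### *3.1. Chamber integrals.*

*3.1.1.* Let $C$ be the chamber on which all $u_i>0$. A *test function* is a polynomial times $e^{-(x,x)}$. For $w\in W$ and $\operatorname{Re}s>0$ put
$$
Z_w(s,\varphi)=\int_{wC}|f|^s\varphi\,du,\qquad Z=Z_1 .
$$
For a function $p:S\to\mathbf Z$ write $p(J)=\sum_{i\in J}p_i$. The test functions are spanned by
$$
\varphi_p=e^{-(x,x)}\prod_iu_i^{p_i-1},\qquad p_i\ge1 .
$$

*3.1.2. Proposition.* Let $s$ be real, in a fixed bounded interval, with $p(J)+sN(J)>0$ for all nonempty $J$. Then the integral $Z(s,\varphi_p)$ converges. It lies between two positive multiples, independent of $s$, of
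$$
\sum_{J_1\subset\dots\subset J_r}\ \prod_{k=1}^r\frac1{p(J_k)+sN(J_k)},\tag{3.1}
$$
where the sum is over the chains of subsets with $|J_k|=k$.

*Proof.* Divide $C$ into the sectors $0<u_{i_1}<\dots<u_{i_r}$, and put $J_k=\{i_1,\dots,i_k\}$. In a sector substitute $u_{i_k}=t_kt_{k+1}\cdots t_r$, with $0<t_k<1$ for $k<r$ and $t_r>0$.

A positive root is comparable to the largest coordinate in its support. That coordinate is the product of those $t_k$ for which $J_k$ contains the support. Thus $f$ is comparable to $\prod t_k^{N(J_k)}$. Moreover
$$
\prod_iu_i^{p_i-1}\,du=\prod_kt_k^{p(J_k)-1}\,dt,
$$
and $(x,x)$ is comparable to $t_r^2$. Integration over the $t_k$ gives (3.1). ∎

*3.1.3. Proposition.* The functions $Z_w(s,\varphi)$ extend meromorphically to $\mathbf C$. For $0<\alpha\le1$, the order of the pole of $Z(s,\varphi)$ at $-\alpha$ is at most the multiplicity of $-\alpha$ as a zero of $b_f$.

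*Proof.* By 3.1.2, $Z(s,\varphi)$ is holomorphic for $\operatorname{Re}s>-1/N$, for every test function $\varphi$. Since $f$ vanishes on the boundary of $C$, we may integrate (1.1) by parts when $\operatorname{Re}s$ is large. This gives
$$
b_f(s)Z(s,\varphi)=Z\bigl(s+1,P^*(s)\varphi\bigr).
$$
The right side is holomorphic for $\operatorname{Re}s>-1-1/N$, which proves the second statement. Iteration proves the first for $Z$, and the other chambers follow by symmetry. ∎

*3.1.4. Proposition.* Let $q=e^{i\pi s}$. For every $w\in W$ and every test function $\varphi$, the sum
$$
\sum_{w'\in W}q^{\ell(w^{-1}w')}Z_{w'}(s,\varphi)\tag{3.2}
$$
is an entire function of $s$. Consequently the order of the pole of $Z(s,\varphi)$ at $-\alpha$ is at most that of $\Omega^{-1}$ at $e^{-i\pi\alpha}$.

*Proof.* Choose $\eta\in wC$, and let $\gamma$ run over the roots that are positive at $\eta$. For $t>0$, each $\gamma(x+it\eta)$ lies in the upper half plane. Using principal branches, form
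$$
\int_V\varphi(x+it\eta)\prod_\gamma\gamma(x+it\eta)^s\,du .
$$
By Cauchy's theorem on the complex lines parallel to $\eta$, this does not depend on $t$. It is entire in $s$, because each $|\gamma(x+it\eta)|$ is bounded below and grows at most linearly.

Now take $\operatorname{Re}s>0$ and let $t\to0$. The factor $\gamma^s$ tends to $|\gamma|^s$ where $\gamma>0$, and to $q|\gamma|^s$ where $\gamma<0$. On $w'C$ exactly $\ell(w^{-1}w')$ of the $\gamma$ are negative. By dominated convergence the limit is (3.2).

Finally, $(q^{\ell(w^{-1}w')})$ is the matrix of right multiplication by $\Omega$, and $s\mapsto q$ is locally biholomorphic. ∎

*3.1.5. Remark. Residues are constants.* For $W=S_n$, identify chambers with multilinear monomials as in Section 1, and let $\mathbf Z(s)$ be the polynomial in the $e_i$ with coefficients $Z_w(s,\varphi)$. Then (3.2) says that every $\partial_{j_n}\cdots\partial_{j_1}\mathbf Z(s)$ is entire. So all these operators kill the leading coefficient $R$ of $\mathbf Z$ at a pole.

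Suppose that the cocycle condition fails there for every $k$ with $2\le k<n$. By 2.2.1 the matrix $\Omega$ for $S_{n-1}$ is invertible at that point. Hence $\partial_jR=0$ for all $j$, and $R$ is one of Frønsdal's constants.

### *3.2. Integral exponents.*

*3.2.1.* We look for an exponent $p$ such that $Z(s,\varphi_p)$ converges for all $s>-\alpha$, while many denominators in (3.1) vanish at $-\alpha$. The integrand is positive, so there can then be no cancellation. The difficulty is that $p$ must be integral.

Put $\delta(J)=p(J)-\alpha N(J)$. This function is additive over components, and by 2.1.2(a)
$$
\delta(J)+\delta(K)=\delta(J\cup K)+\delta(J\cap K)+\alpha\,\nu(J,K).\tag{3.3}
$$
Call $p:X\to\mathbf Z$ *feasible* if $\delta(J)\ge0$ for all $J\subset X$. A feasible $p$ has $p_i\geq\alpha$, and hence $p_i\ge1$. Call $J$ *tight* if $\delta(J)=0$.

If $Y$ is tight and $p$ is feasible on $Y$, then (3.3) gives $\delta(J)\ge\delta(J\cup Y)$ for every $J$. So we have the following rule:

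$(*)$ *To prove feasibility on $X$ it is then enough to check the sets $J$ that contain $Y$.*

For connected $X$ put $c(X)=\max\bigl(|X|,\lceil\alpha N(X)\rceil\bigr)$. If $p(X)=c(X)$, then $\delta(X)\geq0$. In that case $\delta(X)<1$ when $X$ is heavy, and $X$ is tight when it is singular.

*3.2.2. Lemma.* Every connected $X$ carries a feasible $p$ with $p(X)=c(X)$ that has a nested family of $m(X)$ tight sets.

*Proof.* We use induction on $|X|$. If $X$ is light, then $m(X)=0$ and $p\equiv1$ will do.

Let $X$ be heavy. Choose a nested family of $m(X)$ singular sets. Let $Y_1,\dots,Y_k$ be the maximal ones among its members other than $X$, where possibly $k=0$. Let $T$ be the complement of their union in $X$. By 2.1.1, $T$ is not empty.

*Case One: $X$ is not of type $A$.* Fix a vertex of $T$, and let $v$ be a vertex of $T$ at the greatest distance from it. At most one component of $X-\{v\}$ meets $T$. Call that component $Z$, or put $Z=\emptyset$ if there is none. Each of the other components is one of the $Y_i$; let $Y$ be their union.

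Choose $p$ on each component of $X-\{v\}$ by induction, and define $p_v$ by $p(X)=c(X)$. The members of the chosen family other than $X$ avoid $v$. So the tight families of the components, together with $X$ if it is singular, form a nested family of at least $m(X)$ tight sets.

It remains to prove feasibility. The set $Y$ is tight, so by $(*)$ we may assume that $J\supset Y$. The cases $v\notin J$ and $J=X$ are clear. In the remaining case $X-J$ is a nonempty subset of $Z$.

If $Z$ is heavy, then $\delta(Z)<1$. Every root with support $X$ is counted by $\nu(J,Z)$. By (3.3) and 2.1.2(c),
$$
\delta(J)+\delta(Z)\ge\alpha F(X)\ge 2F(X)/h_Z\ge1 .
$$
Hence $\delta(J)>0$.

If $Z$ is light, then $p(Z)=|Z|$, so $p\equiv1$ on $Z$. By (2.2),
$$
p(J)\ge\alpha N(X)-(|X|-|J|)\ge\alpha N(J).
$$

*Case Two: $X$ is of type $A$.* Write $X=\{1,\dots,d\}$. The supports of the positive roots are the intervals, each occurring once. For an interval, both singularity and the value of $m$ depend only on its length. So if $k\ge1$ we may slide the leftmost interval $Y_1$ to the end, and assume that $1\in Y_1$.

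Let $T=\{t_1<\dots<t_l\}$, and put $t_0=0$ and $t_{l+1}=d+1$. For $0\le a\le l$ let
$$
X_a=\{1,\dots,t_{a+1}-1\}.
$$
Choose $p$ on each $Y_i$ by induction. Then define $p$ at $t_1,\dots,t_l$ in succession by $p(X_a)=c(X_a)$ for $1\le a\le l$. Since $X_l=X$, we have $p(X)=c(X)$. As before there is a nested family of at least $m(X)$ tight sets.

By $(*)$ it is enough to check the components of sets that contain all the $Y_i$. Such a component is an interval
$$
J=\{t_a+1,\dots,t_{b+1}-1\},\qquad 0\le a\le b\le l .
$$
If $a=b$, then $J$ is one of the $Y_i$. If $a=0<b$, then $J=X_b$. In both cases $\delta(J)\geq0$.

Now let $1\le a<b$. Then $J\cup X_a=X_b$, while $J\cap X_a$ is empty or is one of the $Y_i$. The number $\nu(J,X_a)$ counts the intervals in $X_b$ that contain both $t_a$ and $t_{a+1}$, so it is at least $t_a$. By (3.3),
$$
\delta(J)+\delta(X_a)\ge\alpha t_a .\tag{3.4}
$$

Suppose that $X_a$ is heavy, so that $\delta(X_a)<1$. If $k\ge1$, then $t_a\ge t_1=h_{Y_1}\ge2/\alpha$. If $k=0$, then $2t_a\ge t_a+1=h_{X_a}\ge2/\alpha$. In both cases $\alpha t_a\ge1$, and (3.4) gives $\delta(J)>0$.

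Suppose that $X_a$ is light. Then $k=0$, since otherwise $X_a$ would contain the heavy set $Y_1$. Thus $J=X_b-X_a$ and $p(J)=c(X_b)-|X_a|$. If $X_b$ is light, this equals $|J|$, which exceeds $\alpha N(J)$ because $J$ is light. If $X_b$ is heavy, it is at least $\alpha N(J)$ by (2.2). ∎

*3.2.3. Proposition.* For every $\alpha>0$ there is a test function $\varphi$ such that $Z(s,\varphi)$ has a pole of order at least $m(S)$ at $-\alpha$.

*Proof.* Apply the lemma to each component of $S$. We obtain a feasible $p$ and a nested family of tight sets $K_1,\dots,K_m$, with $m=m(S)$. Number them in order of increasing size.

The components of $K_1\cup\dots\cup K_j$ are members of the family, so this union is tight. By 2.1.1 these $m$ unions increase strictly with $j$. They can therefore be completed to one of the chains in (3.1).

For real $s>-\alpha$ and nonempty $J$ we have
$$
p(J)+sN(J)=\delta(J)+(s+\alpha)N(J)>0 .
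$$
So the integral $Z(s,\varphi_p)$ converges on the half plane $\operatorname{Re}s>-\alpha$, and agrees there with its meromorphic continuation. By 3.1.2 it is at least a positive multiple of $(s+\alpha)^{-m}$ as $s$ decreases to $-\alpha$. ∎

**3.2.4. Theorem.** For every finite Coxeter group, the Bernstein–Sato polynomial of the product of the positive roots is given by (1.5).

*Proof.* Let $0<\alpha\le1$. By 2.2.4, the multiplicity of $-\alpha$ in $b_f$ is at most $m(S)$. By 3.1.3 and 3.2.3 it is at least $m(S)$.

For such $\alpha$ the inequality $\alpha N(J)\le2N(J)-|J|$ is automatic. So $-\alpha$ is a zero of $B_J$ exactly when $J$ is singular, and it is then a simple zero. Hence the right side of (1.5) also vanishes at $-\alpha$ to order $m(S)$.

Both sides of (1.5) are monic and have only negative real zeros. On both sides the zeros, counted with multiplicity, are symmetric about $-1$. For $b_f$ this is (1.4), and for each $B_J$ it is evident. The two sides are therefore equal. ∎

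**3.2.5. Theorem.** For every finite Coxeter group, the least common denominator of the coefficients of $\Omega^{-1}$ is given by (1.6).

*Proof.* The order of vanishing of (1.6) at $q_0$ is the number $m(S)$ of 2.2.1. By that proposition, (1.6) is a common denominator.

Let $q_0$ be a zero of (1.6), and write $q_0=e^{-i\pi\alpha}$ with $\alpha\ge1$. Every connected set is then heavy. So the two meanings of "singular", in 2.2.1 and in 2.2.2, coincide. By 3.1.4 and 3.2.3, the pole of $\Omega^{-1}$ at $q_0$ has order at least $m(S)$. ∎

*3.2.6. Corollary.* The conjecture (1.2) of Bapat and Walters is true.

*Proof.* For connected $S$, Theorem 3.2.4 and (2.1) give
$$
b_f=B_S\cdot\operatorname*{lcm}_{J\subsetneq S}b_{f_J},
$$
where $b_{f_J}$ is the product of the polynomials of the components of $J$. In type $A_{n-1}$, the proper subsets $J$ correspond to the decompositions $n=n_1+\dots+n_k$ with $k\geq2$. Also $|S|=n-1$, $N=\binom n2$ and $2N-|S|=(n-1)^2$. ∎

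## 4. Other arrangements.

The argument of 2.2.3 applies to any central arrangement, and (1.4) holds for any free one. The lower bound is more special. It uses a real simplicial chamber that sees every localization of the arrangement up to symmetry, and it uses the inequalities 2.1.2(b) and (c). We make no claim for other free arrangements. Whether their multiplicities are always determined by the intersection lattice is the natural next question.

## Appendix. Examples.

<u>$I_2(k)$.</u> The maximal nested families consist of one vertex and the whole diagram. We recover the known formula for $k$ lines, $b_f=(s+1)\prod_{j=2}^{2k-2}(s+j/k)$.

<u>$A_3$.</u> Here
$$
b_4=(s+1)^3(s+\tfrac23)^2(s+\tfrac43)^2(s+\tfrac12)(s+\tfrac56)(s+\tfrac76)(s+\tfrac32).
$$
For $\alpha=\frac23$ take $p=(1,1,2)$, with tight sets $\{1,2\}$ and $S$. For $\alpha=\frac56$ take $p=(1,2,2)$, with tight set $S$.

<u>$A_4$.</u> Since $b_3b_2$ divides $b_4$, we get $b_5=b_4\prod_{j=4}^{16}(s+j/10)$. The double zero at $-\frac12$ is seen by $p=(1,1,1,2)$.

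<u>$A_7$.</u> For $\alpha=\frac56$ the singular sets are the intervals of three vertices. Two of them fit side by side, and $p=(1,2,2,14,1,2,2)$ gives a double zero of $b_8$.

The same pair accounts for the failure of Zagier's conjecture. For $n\le7$, the left-normed bracketing is optimal at every root of unity, and his product is the least denominator. For $n=8$ the least denominator is his product times $1-q^2+q^4$.

<u>$H_3$.</u> Here
$$
b_f=(s+1)(s+\tfrac23)(s+\tfrac43)\prod_{j=2}^{8}(s+j/5)\prod_{j=3}^{27}(s+j/15).
$$

<u>$E_8$.</u> For $\alpha=\frac12$ every singular set has at least three vertices, so a nested family has at most six members. The chain $A_3\subset D_4\subset D_5\subset D_6\subset D_7\subset E_8$ has $N=6,12,20,30,42,120$, and all its members are singular. So $-\frac12$ and $-\frac32$ have multiplicity six.
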